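\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\def\ZZ{{\mathbf Z}}
\def\NN{{\mathbf N}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\CC{{\mathbf C}}
\def\A{{\mathbf A}}
\def\PP{{\mathbf P}}
\def\Gm{{\mathbf G}_m}
\def\cO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cMcon{\mathcal{M}^{\rm con}}
\def\cX{\mathcal{X}}
\def\cD{\mathcal{D}}
\def\frm{\mathfrak{m}}
\def\ba{{\mathbf a}}
\def\by{{\mathbf y}}
\def\bz{{\mathbf z}}
\newcommand{\lb}{[\negthinspace[}
\newcommand{\rb}{]\negthinspace]}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
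\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Limits of minimal log discrepancies]{Limits of minimal log discrepancies of conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A variety is conical if all of its germs are quasi-homogeneous. We prove Shokurov's ACC Conjecture for minimal log discrepancies of conical klt varieties in every dimension, allowing boundaries with coefficients in a finite set. When the coefficients are rational, so is every limit of such minimal log discrepancies. The results cover all isolated quasi-homogeneous klt singularities and all klt reductive quotient singularities, with no bound on the embedding dimension or on the index. The proof extends two properties of lattice points to valuations on a klt cone: they can be added, and they satisfy a form of Dirichlet's approximation theorem.
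\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. A \emph{cone pair} $(X,\Delta)$ consists of the spectrum $X$ of a finitely generated normal graded domain $R=\bigoplus_{d\geq0}R_d$ with $R_0=\CC$, and an effective $\RR$-divisor $\Delta$ invariant under the action of $\Gm$. A pair is \emph{conical} if its analytic germ at every closed point is isomorphic to the germ of a cone pair at its vertex. For $n\geq1$ and $I\subseteq[0,1]$, let
$$
\cM_n(I):=\{\mld_x(X,\Delta)\},
$$
where $(X,\Delta)$ runs over the $n$-dimensional log canonical pairs with coefficients in $I$, and $x$ over the closed points of $X$. We denote by $\cMcon_n(I)$ the subset obtained when $X$ is klt (in particular, $\QQ$-Gorenstein) and $(X,\Delta)$ is conical.

The main problem about these sets is Shokurov's \emph{ACC Conjecture} \cite{Sho88}.

\begin{conjecture}\label{conj}
If $I$ satisfies the descending chain condition, then $\cM_n(I)$ satisfies the ascending chain condition.
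\end{conjecture}

For log canonical thresholds the corresponding questions are settled. Their limits on smooth varieties were shown to be rational in \cite{dFM}, and the ascending chain condition was proved in \cite{dFEM} and \cite{HMX}. Shokurov showed in \cite{Sho04} that termination of flips follows from Conjecture~\ref{conj} for finite $I$, together with the lower semicontinuity of minimal log discrepancies. A proof of the latter appears in the recent preprint \cite{Lan}.

Conjecture~\ref{conj} is known for surfaces \cite{Ale} and for terminal threefolds \cite{HLL}. In arbitrary dimension it is known for toric pairs \cite{Bor,Amb06}, for quotient singularities without boundary \cite{NS}, and for exceptional singularities \cite{HLS}. When $I$ is finite, it is also known for varieties of fixed Gorenstein index \cite{Nak}. As for cones, Moraga \cite{Mor} proved that $\epsilon$-lc cones with bounded isotropy groups have finitely many minimal log discrepancies. Li and Zhou \cite{LZ} used orbifold rational curves to bound the minimal log discrepancy of an isolated klt cone by its dimension.

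\bigskip

Our goal is to treat all conical singularities, with no boundedness assumption.

\begin{theorem}\label{main1}
For every $n$ and every finite set $I$, the set $\cMcon_n(I)$ satisfies the ascending chain condition.
\end{theorem}

\begin{theorem}\label{main2}
If $I$ is finite, then every accumulation point of $\cMcon_n(I)$ lies in the $\QQ$-linear span of $I\cup\{1\}$. In particular, it is rational if $I\subseteq\QQ$.
\end{theorem}

A cone is conical as soon as it is conical away from the vertex. Good quotients of smooth varieties are conical by Luna's slice theorem. Hence we obtain the following special cases.

\begin{corollary}\label{cor1}
Consider the $n$-dimensional klt singularities of the following two kinds:
\begin{enumerate}
\item[i)] quasi-homogeneous singularities that are isolated or, more generally, have only quotient singularities away from the vertex;
\item[ii)] singularities of quotients $V/\!/G$, with $V$ smooth and affine and $G$ reductive, both of arbitrary dimension.
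\end{enumerate}
Their minimal log discrepancies satisfy the ascending chain condition, and all the accumulation points are rational.
\end{corollary}

Combining Theorem~\ref{main1} with \cite{Sho04} and \cite{Lan} gives a termination statement.

\begin{corollary}\label{cor2}
In any dimension, there is no infinite sequence of flips of projective $\QQ$-factorial conical klt pairs.
\end{corollary}

We do not prove Conjecture~\ref{conj} for singularities that are not conical, nor for infinite $I$.

The proof is modeled on the toric case, where the result comes from recurrence in a compact torus \cite{Law,Bor}. Suppose that $g$ is a diagonal matrix of finite order, with eigenvalues $e^{2\pi i\theta_j}$ and age $\sum\theta_j$. Dirichlet's theorem gives a bounded $k$ for which all $k\theta_j$ are close to integers, and then, apart from boundary effects, $g^{1+k}$ has almost the same age as $g$. Ages are additive modulo $\ZZ$. So if the ages of a sequence of matrices approached a limit from below, suitable powers would have smaller ages.

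The age makes sense for an automorphism of any klt germ, as a minimum of log discrepancies, but in general there are no numbers $\theta_j$. Our key result, Theorem~\ref{recurrence}, is that the recurrence persists on conical germs. A valuation on a cone splits into a multiple of the grading and a transversal part. The transversal part is handled by induction on the dimension. Passing from $g$ to $g^{1+k}$ multiplies the grading part by $1+k$, and we remove the excess by adding a valuation centered at infinity. Thus we need to know that valuations can be added, and that a suitable valuation at infinity exists.

Besides \cite{BCHM} and the boundedness of Fano varieties \cite{Bir21}, these two steps use two recent results, cited from preprints. One is the existence of very free curves in the smooth locus of a klt Fano variety \cite{Xu,CT}. The other is the theorem of Birkar and Chen on Fano type fibrations \cite{BC}. They are stated as Theorems~\ref{free} and~\ref{BCthm}. From \cite{dFM} we borrow the use of an ultrafilter to handle sequences of singularities.

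In \S2 we define ages and collect the properties of conical pairs. In \S3 we add valuations by letting two points on a curve collide. The approximation theorem is proved in \S4, and the main results in \S5. In \S6 we prove Corollary~\ref{cor2} and comment on the general case.

\section{Twisted valuations and conical pairs}

By a \emph{valuation} of a function field we mean $c\cdot\ord_E$, where $E$ is a prime divisor on a normal model and $c\in\QQ_{\geq0}$. It is \emph{integral} if its values lie in $\ZZ$. If $B$ is a divisor, not necessarily effective, on a normal variety $X$ and $K_X+B$ is $\RR$-Cartier, we write $A_B(v)$ for the log discrepancy of $v$ with respect to $(X,B)$. For a nonzero rational form $\omega$ of top degree we put $A_\omega(c\cdot\ord_E)=c(1+\ord_E\omega)$. This is unchanged when $v$ and $\omega$ are extended to a finite field extension.

Given a valuation $v$ of $K$ and $\beta\in\QQ$, the \emph{Gauss extension} of $v$ to $K(z)$ with $z\mapsto\beta$ takes $\sum\phi_jz^j$ to $\min_j(v(\phi_j)+j\beta)$. For every valuation $\xi$ of $K(z)$ we have
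\begin{equation}\label{gauss}
A_{\omega\wedge dz/z}(\xi)\geq A_\omega(\xi|_K),
\end{equation}
with equality for Gauss extensions. Indeed, if $\xi|_K$ is a multiple of $\ord_E$, then $E\times\PP^1+\{z=0\}+\{z=\infty\}$ has simple normal crossings over the generic point of $E$, and the Gauss extensions are its monomial valuations. The same holds in the presence of a boundary.

Let $g$ be an automorphism of finite order of a variety $X$. A valuation $v$ of $\CC(X)$ is \emph{$g$-twisted} if
$$
g^*\phi=e^{2\pi i\,v(\phi)}\phi\qquad\text{for every eigenvector $\phi\in\CC(X)$ of $g^*$.}
$$
Such a valuation is $g$-invariant, and $g$ fixes its center pointwise. If $\omega$ is an eigenvector of $g^*$, then $g^*\omega=e^{2\pi iA_\omega(v)}\omega$, as one sees by writing $\omega$ as a function times an invariant form.

Suppose that $g^r=1$. Let $X_g\to\A^1=\Spec\CC[t]$ be the quotient of $X\times\Spec\CC[t^{1/r}]$ by the automorphism that acts by $g$ on $X$ and multiplies $t^{1/r}$ by $e^{2\pi i/r}$. A divisor $F$ over $X_g$ with $\ord_F(t)=1$ extends uniquely to $\CC(X)(t^{1/r})$, and the extension restricts to a $g$-twisted valuation of $\CC(X)$. Conversely, if $v$ is $g$-twisted, then its Gauss extension with $t\mapsto1$ defines such a divisor, which we denote by $F_v$.

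Now let $(X,\Delta)$ be a klt pair preserved by $g$, and let $x$ be a closed point fixed by $g$. We put
\begin{align*}
\age_x(g)&:=\inf\{A_\Delta(v)\mid \text{$v$ is $g$-twisted, with center $\{x\}$}\},\\
\age^\circ_x(g)&:=\inf\{A_\Delta(v)\mid \text{$v$ is $g$-twisted, with center containing $x$}\}.
\end{align*}

\begin{lemma}\label{ages}
These infima are attained when finite. They depend only on $\widehat{\cO_{X,x}}$, together with $\Delta$ and $g$. Moreover, $\age^\circ$ does not change if we multiply $X$ by a smooth curve with trivial action.
\end{lemma}

\begin{proof}
The divisor $\Delta\times\A^1+\{t^{1/r}=0\}$ descends to a log canonical boundary on $X_g$. By (\ref{gauss}), the two numbers are the infima of its log discrepancies over the divisors $F$ with $\ord_F(t)=1$ whose center equals, respectively contains, the image $x_g$ of $(x,0)$.

Take a log resolution of this pair, which in the first case also resolves the ideal of $x_g$. The center of $F$ on it lies on a unique component $F_0$ of $\{t=0\}$, and $\ord_{F_0}(t)=1$. The divisor $F_0$ satisfies the same condition on the center, and its log discrepancy is at most that of $F$. So the infima can be taken over the components of $\{t=0\}$. The assertions follow, since log resolutions are preserved by completion (see \cite[\S2]{dFM}) and by products with a smooth curve.
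\end{proof}

We next show that conical pairs are stable under the operations needed for induction. The argument for iii) is a variant of the cancellation theorem of \cite{HaM}.

\begin{lemma}\label{conical}
Let $(X,\Delta)$ be a pair.
\begin{enumerate}
\item[i)] If it is conical, then so is its pull-back to any finite normal cover that is \'etale in codimension one.
\item[ii)] Suppose that it is conical, and that $g$ is an automorphism of finite order of the pair fixing $x$. Then the completion of $(X,\Delta,g)$ at $x$ is isomorphic to the completion at the vertex of a conical cone pair with an automorphism commuting with $\Gm$.
\item[iii)] If $(X,\Delta)\times\Gm$ is conical, then so is $(X,\Delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The smooth locus of a cone has the same fundamental group as the smooth locus of a small neighborhood of the vertex. Hence a cover as in i) of the germ at the vertex extends to the cone. The action of $\Gm$ lifts to it after an isogeny, which proves i).

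Let $\cO=\widehat{\cO_{X,x}}$, with maximal ideal $\frm$. We encode $\Delta$ by the ideals of the reduced divisors formed by the components with a given coefficient. By \cite{Art}, formally isomorphic pairs are analytically isomorphic. Call an automorphism of $(\cO,\Delta)$ \emph{contracting} if its eigenvalues on $\frm/\frm^2$ have absolute value $<1$. We claim that if one exists, then for every automorphism $g$ of finite order there is an action of $\Gm$ on $(\cO,\Delta)$ that commutes with $g$ and has positive weights on $\frm/\frm^2$. The sum of its weight spaces is then the ring of a cone pair with completion $\cO$.

The automorphisms of $(\cO,\Delta)$ form a pro-affine group, and the kernel of its action on $\frm/\frm^2$ is pro-unipotent. By \cite{HM} it has a Levi subgroup $H$ containing $g$. A contracting automorphism has the same eigenvalues as its projection to $H$, and a power of the semisimple part of this projection lies in a maximal torus $T$. So $T$ has a cocharacter that is positive on all weights of $\frm/\frm^2$. The sum of its translates under the finite group $N_H(T)/T$ is still positive, and it is central in $H$. This proves the claim. It also proves ii): the resulting cone pair is conical near the vertex, hence everywhere.

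For iii), write $\cO=\cO'\lb z_1,\dots,z_l\rb$, with $\Delta$ pulled back from $\cO'$ and $l$ maximal. By Zariski's lemma, every derivation of $\cO'$ preserving the boundary vanishes at the closed point. Therefore the values at the closed point of the derivations of $\cO''=\cO'\lb z_1,\dots,z_{l+1}\rb$ preserving the boundary span exactly the $z$-directions.

By assumption $\cO''$ has a contracting automorphism, and its tangent map preserves these directions. Compose it with the inclusion $\cO'\to\cO''$ and with the quotient by $(z_1,\dots,z_{l+1})$. We get an endomorphism of $\cO'$ that preserves the boundary, and whose tangent map is the one induced modulo the $z$-directions. It is thus a contracting automorphism. By the claim, $\cO'$ is the completion of a cone pair, and hence so is $\cO$.
\end{proof}

We end this section with notation for cones, to be used in \S\S3--5. Let $(X,\Delta)$ be a klt cone pair of dimension $n\geq1$, with $K_X$ Cartier and $\Delta$ rational. In particular, $X$ has canonical singularities. We may assume that $\Gm$ acts faithfully. Fix a homogeneous generator $\omega$ of $\omega_X$, write $\Delta=\frac1l\dv(\phi_0)$ with $\phi_0\in R$ homogeneous, and put
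$$
A(v):=A_\omega(v)-v(\phi_0)/l .
$$
This is $A_\Delta(v)$ if $v$ is centered on $X$, but it is defined for all $v$. Let $\phi_1,\dots,\phi_N$ be homogeneous generators of $R$ of positive degree, let $w$ be the valuation given by the grading, and put
$$
a:=A(w)>0,\qquad s(v):=\min_i\frac{v(\phi_i)}{\deg\phi_i},\qquad \dep(v):=a\cdot s(v).
$$
Then $v$ is centered on $X$ if and only if $s(v)\geq0$, and at the vertex if and only if $s(v)>0$.

The \emph{homogenization} $\bar v$ of $v$ takes an element of $R$ to the minimum of $v$ on its homogeneous components. We have $s(\bar v)=s(v)$. Since $\CC(X)=\CC(X)^{\Gm}(z)$, with $z$ of degree one, and $\bar v$ is a Gauss extension, (\ref{gauss}) gives $A(\bar v)\leq A(v)$. If $v=\bar v$ and $\beta\in\QQ$, we denote by $v+\beta w$ the homogeneous valuation taking $\phi\in R_d$ to $v(\phi)+\beta d$. This operation adds $a\beta$ to both $A$ and $\dep$. Applying it with $\beta=-s(v)$, we see that
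\begin{equation}\label{Adep}
A(v)\geq\dep(v)\quad\text{for every $v$.}
\end{equation}
If $g$ commutes with $\Gm$ and $v$ is $g$-twisted, then $\bar v$ is $g$-twisted. Moreover, $\bar v+\beta w$ is twisted by the product of $g$ with $e^{2\pi i\beta}\in\Gm$.

Let $\overline X=\Proj R[z_0]$, with $\deg z_0=1$, and let $S=\overline X\smallsetminus X$ be the ample prime divisor at infinity. The function $A$ is the log discrepancy for $\overline\Delta+(1+a)S\sim_\QQ-K_{\overline X}$, and $v(S)=\max\{0,-s(v)\}$. Hence
\begin{equation}\label{compact}
A_{\overline\Delta}(v)=A(v)+(1+a)\max\{0,-s(v)\}.
\end{equation}
By (\ref{Adep}), the pair $(\overline X,\overline\Delta)$ is klt, and $-(K_{\overline X}+\overline\Delta)$ is ample. Taking $\Delta=0$ shows that $\overline X$ is a klt Fano variety.

\section{Sums of valuations via collisions of arcs}

In this section we fix a cone pair as above, and an automorphism $g$ of the pair that has finite order and commutes with $\Gm$. Our goal is the following substitute for the addition of lattice points.

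\begin{theorem}\label{addition}
If $v$ is a $g$-twisted valuation and $b$ is an integral valuation of $\CC(X)$, then there is a $g$-twisted valuation $u$ such that
$$
A(u)\leq A(v)+A(b)\quad\text{and}\quad\dep(u)\geq\dep(v)+\dep(b).
$$
\end{theorem}

By iteration, we may assume that $b=\ord_D$ for a prime divisor $D$. We choose the generators $\phi_i$ to be eigenvectors of $g^*$, and if $\Delta\neq0$ we include $\phi_0$ among them. Let $\cX\subseteq\A^N\times\A^2$ be the closure of the set of points $(y,t,p)$ with $t(t-p)\neq0$ and
$$
\big(t^{v(\phi_i)}(t-p)^{b(\phi_i)}y_i\big)_{1\leq i\leq N}\in X.
$$
A change of the branch of $t^{1/r}$ acts by a power of $g$, so this is well-defined. Over $\{t(t-p)\neq0\}$ the family $\cX$ is \'etale locally trivial with fiber $X$, and it carries the single-valued relative form
$$
\Omega:=t^{-A_\omega(v)}(t-p)^{-A_\omega(b)}\,\omega .
$$
We write $\cX_p$ for the fiber over a value of $p$, viewed as a family over the $t$-line.

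Let $k\supseteq\CC$ be algebraically closed, and let $\alpha,p\in k$. An \emph{arc at $\alpha$} is a section of $\cX_p$ over $k\lb t-\alpha\rb$. A \emph{wedge} is a section $\Gamma$ of $\cX$ over $k\lb\tau,t-\alpha\rb$, where now $p\in k\lb\tau\rb$. Setting $\tau=0$ gives its \emph{special arc}. For every $\alpha'$ in the algebraic closure of $k(\!(\tau)\!)$ that specializes to $\alpha$, expanding $\Gamma$ in $t-\alpha'$ gives a \emph{nearby arc} $\Gamma_{\alpha'}$.

An arc is \emph{good} if it factors through a morphism $W\to\cX_p$ with the following properties: $W$ is smooth over $k\lb t-\alpha\rb$, the morphism is an open immersion over $k(\!(t-\alpha)\!)$, and $\Omega$ extends to a generator of the relative canonical sheaf of $W$. For example, an arc at $\alpha\notin\{0,p\}$ through a smooth point of the fiber is good. Good arcs are preserved by the action of $\Gm(k\lb t-\alpha\rb)$.

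The class of \emph{admissible} arcs is the smallest one that contains the good arcs, and contains the special arc of a wedge whenever it contains all of its nearby arcs.

\begin{proposition}\label{collision}
Suppose that there is an admissible arc $\gamma_0$ over $\CC$, with $\alpha=p=0$, whose generic point is a smooth point of its fiber. Then the conclusion of Theorem~\ref{addition} holds.
\end{proposition}

\begin{proof}
We use a finite-dimensional model for arcs, in the manner of Drinfeld \cite{Dri}.

\emph{Step 1: the model.} Write $y=(y',y'')$, where $y'$ consists of $n$ coordinates that are \'etale on the fiber at the generic point of $\gamma_0$. Choose $f=(f_1,\dots,f_{N-n})$ in the ideal of $\cX$ such that $J=\det(\partial f/\partial y'')$ is nonzero on $\gamma_0$. Let $\delta$ be a polynomial multiple of $t(t-p)J$, nonzero on $\gamma_0$, such that $V(f)$ and $\cX$ agree where $\delta\neq0$. On this locus $\Omega=h\,dy'/J$ for a unit $h$. We can write $h=h_1/\delta^j$, with $h_1h_2\equiv\delta^{2j}$ modulo $(f)$ for some polynomials $h_1$ and $h_2$. Fix $M\geq2j+3$.

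Let $\cD_e$ be the scheme of finite type parametrizing triples $(p,q,y)$, where $q$ is a monic polynomial in $t$ of degree $e$ and $y$ is an $N$-tuple of polynomials modulo $q^M$, such that
$$
f(y)\equiv0\pmod{q^M},\qquad \delta(y)\equiv q\cdot(\text{unit})\pmod{q^M}.
$$
An arc $\gamma$ at $\alpha$ with $e=\ord\delta(\gamma)<\infty$ gives a point of the fiber $\cD_{e,p}$, with $q=(t-\alpha)^e$. We put
$$
c(\gamma):=nMe+\ord h(\gamma)-\dim_\gamma\cD_{e,p}.
$$
This is zero if $e=0$.

If $\gamma$ is the special arc of a wedge $\Gamma$, then
\begin{equation}\label{semicont}
c(\gamma)\leq\sum_{\alpha'}c(\Gamma_{\alpha'}).
\end{equation}
Indeed, Weierstrass preparation gives $\delta(\Gamma)=q\cdot(\text{unit})$, with $q$ distinguished of degree $e$. Division by $q^M$ then gives a $k\lb\tau\rb$-point of $\cD_e$. The local dimension of the fibers over the $p$-line is upper semicontinuous. At the generic point it is the sum of the contributions of the roots of $q$, because by the Chinese Remainder Theorem $\cD_{e,p}$ is \'etale locally a product. Finally, $h_1(\Gamma)$ divides a power of $q$. So the order of $h$ on $\gamma$, like that of $\delta$, is the sum of its orders on the nearby arcs.

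\emph{Step 2: dimensions at a fixed position.} Let $C$ be a cylinder of arcs at $\alpha$ on which $\ord\delta=e>0$, and on which $\ord h$ and $\ord J$ are constant. Lift these arcs to a resolution, and stratify $C$ by the order $o$ of $\Omega$ there. The \emph{weight} $\wt(C)$ is the minimum of $\codim(C_o)+o$ over the strata $C_o$. It is independent of the model, by the change of variables formula (see \cite{CNS}).

By Newton's lemma, for every $y\in k\lb t-\alpha\rb^N$ with $\ord\delta(y)=e$ and $\ord f(y)\geq Me$ there is a unique arc $\tilde y$ such that $\tilde y'=y'$ and $\ord(\tilde y-y)\geq(M-1)e$. Moreover, the map $y\mapsto(\tilde y,f(y))$ identifies the set $\widehat C$ of those $y$ for which $\tilde y\in C$ with $C\times(t-\alpha)^{Me}k\lb t-\alpha\rb^{N-n}$. Since $dy=(dy'/J)\wedge df$, the change of variables formula gives
$$
\codim\widehat C=\wt(C)-\ord h+(N-n)Me .
$$
So the image of $\widehat C$ in $\cD_{e,p}$ has dimension at least
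\begin{equation}\label{dimfixed}
nMe+\ord h-\wt(C).
\end{equation}
Equality holds if $C$ consists of all arcs at $\alpha$ with the given orders of $\delta$, $h$ and $J$, as $\widehat C$ is then the full inverse image of its image.

\emph{Step 3: $c(\gamma)\leq0$ for good arcs.} Choose relative formal coordinates $x$ on $W$ in which $\gamma$ is given by $x=0$. Write $\delta=(t-\alpha)^i\delta_1$, with $\delta_1$ not divisible by $t-\alpha$. The reduced divisor $\{\delta_1=0\}$ is finite over the $x$-space. Over a dense open subset it is \'etale and disjoint from $\{t=\alpha\}$. Consider the wedge $x=x(\tau)$ given by a formal curve through $0$ whose generic point lies in this subset. By (\ref{semicont}) it is enough to treat its nearby arcs with $e>0$, which are of two kinds.

The first is the arc at $\alpha$, on which $\delta_1$ is a unit. It belongs to an irreducible cylinder of weight $0$ with the same $e$, so (\ref{dimfixed}) gives $c\leq0$.

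The others lie over points $\alpha'\notin k$. They pass through a smooth point of the fiber, and there they meet a component of the reduced divisor $\{\delta=0\}$ transversally at a smooth point. Such arcs form an irreducible family with constant $e$, in which the position varies. Those at a general position form a set of weight $1$. Adding $1$ to (\ref{dimfixed}) for the position, we again get $c\leq0$.

It now follows from (\ref{semicont}) that $c(\gamma_0)\leq0$.

\emph{Step 4: conclusion.} The colengths of the ideals $(q^M,h_1(y))$ and $(q^M,h_2(y))$ are upper semicontinuous on $\cD_{e,0}$, and their sum is constant. Hence the total order of $h$ at the roots of $q$ is locally constant. The same argument applies to the factor $t$ of $\delta$, so $0$ remains a root of $q$ near $\gamma_0$.

Take an irreducible component of maximal dimension of $\cD_{e,0}$ through $\gamma_0$. Over a root $\alpha\neq0$ the family is trivial with fiber $X$, and $\Omega$ is a unit times $\omega$. As $X$ is canonical, every set of arcs at $\alpha$ has weight $\geq0$. If this root varies along the component, then in general $\delta$ does not vanish identically on the fiber over it, and the set of arcs with $\ord\delta>0$ has weight $\geq1$. Thus the weight pays for the position of the root. Summing (\ref{dimfixed}) over the roots, we obtain
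$$
\dim_{\gamma_0}\cD_{e,0}\leq nMe+\ord h(\gamma_0)-\wt(C)
$$
for some nonempty set $C$ of arcs at $0$. Therefore $\wt(C)\leq c(\gamma_0)\leq0$.

Hence a resolution of the main component of $\cX_0$ contains a divisor $F$ with $\ord_F(t)=1$ along which $\Omega$ has order $\leq0$. This order equals $A_{\Omega\wedge dt/t}(\ord_F)$. The main component is birational to $X_g$, so $F$ induces a $g$-twisted valuation $u$. By (\ref{gauss}), we have $A_\omega(u)\leq A_\omega(v)+A_\omega(b)$. Since the $y_i$ are regular along $F$, we have $u(\phi_i)\geq v(\phi_i)+b(\phi_i)$ for all $i$. These inequalities imply the two in the theorem.
\end{proof}

To construct $\gamma_0$ we need rational curves that avoid the singular locus.

\begin{theorem}[\cite{Xu}; {\cite[Corollary~6.2]{CT}}]\label{free}
The smooth locus of a klt Fano variety contains a very free rational curve.
\end{theorem}

Let $U\subseteq\overline X$ be the union of $X_{\rm sm}$ with a dense $g$-stable open subset of $S$, along which $\overline X$ is a line bundle over a smooth base. The complement of $U$ has codimension $\geq2$. A general deformation of a very free curve avoids any given subset of codimension $\geq 2$ (see \cite[II.3.7]{Kol}), so $U$ contains very free curves. By \cite[IV.3.9.4]{Kol}, there is a dense open subset $U_0\subseteq U$, stable under $g$ and $\Gm$, such that any two geometric points of $U_0$ lie on a rational curve in $U$.

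Poles can be removed by scaling. Suppose that a point of $U$ with values in a discrete valuation ring meets $S$ along $\dv(\pi)$. Acting on it by $\pi$ gives a point of $X_{\rm sm}$ with values in the same ring.

\begin{lemma}\label{removal}
Let $\beta\in X_{\rm sm}(k(\!(\lambda)\!))$. Suppose that there is a morphism $\Phi\colon\PP^1_{k(\!(\lambda)\!)}\to U$ with $\Phi(0)=\beta$ and $\Phi(\infty)\in X_{\rm sm}(\CC)$. Then for some $\rho\geq0$ the point $\lambda^\rho\cdot\beta$ is the restriction to $\tau=0$ of a morphism $\Spec k\lb\tau,\lambda\rb\to X$ that maps the punctured spectrum to $X_{\rm sm}$.
\end{lemma}

\begin{proof}
Consider the point $\Phi(\tau/\lambda^i)$. It extends to a morphism to $U$ at every prime of height one other than $(\lambda)$, since the local ring there contains $k(\!(\lambda)\!)$. For $i\gg0$ it also extends at $(\lambda)$, with value $\Phi(\infty)$, by continuity of $\Phi$ at $\infty$.

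Let $\pi\in k\lb\tau,\lambda\rb$ be an equation for the inverse image of $S$. It is prime to $\tau$, so we may assume that $\pi(0,\lambda)=\lambda^\rho$. Acting by $\pi$ gives a map to $X_{\rm sm}$ on the punctured spectrum. It extends across the closed point because $X$ is affine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{addition}]
We first construct a family of curves on which a point of type $b$ moves while a point of type $v$ stays fixed.

Let $Y\to\overline X$ be a $g$-equivariant projective resolution containing $D$. We may assume that it is an isomorphism over a $g$-stable open subset $U'\subseteq U$ whose complement has codimension $\geq2$ in $\overline X$ and is a divisor in $Y$. Let $W\to\PP^1$ be a smooth projective model of $Y_g$ that agrees with it over $\Gm$ and contains $F_v$. Over $\Gm$ we have the open subset $U'_g$ of $W$; its complement is a divisor $H$. Let $D_W$ be the closure of the image of $D\times\Gm$.

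A general complete intersection curve $C\subseteq W$ meets $F_v$ transversally at a general point $c_0$, and $D_W$ transversally at a general point $c_1$. In particular, $t$ is a local parameter at $c_0$. Let $\Sigma=(C\cap H)\smallsetminus\{c_1\}$. We view $C$ as a section of a resolution of $W\times_{\PP^1}C\to C$.

Attach to this section many general very free curves contained in the fibers of $U'_g$, and smooth the resulting comb, as in \cite[\S2]{GHS} and \cite[\S4]{HT}. For any given $i$ this yields a section $\sigma$ that agrees with $C$ to order $i$ along $\Sigma\cup\{c_1\}$, and whose normal bundle $\mathcal N$ satisfies $H^1(C,\mathcal N(-i\Sigma-c_1))=0$. The teeth are disjoint from $H$. So for $i\gg0$, comparing degrees gives $\sigma^*H=H|_C$.

The deformations of $\sigma$ that are constant along $i\Sigma$ dominate the fiber over $c_1$. Let $\sigma_\lambda$ be a general one-parameter family of them. The transversal intersection with $D_W$ at $c_1$ moves to a nonconstant point $c(\lambda)$, and by degree $\sigma_\lambda^{-1}(H)\subseteq\Sigma\cup\{c(\lambda)\}$. After passing to a finite cover of the parameter curve and completing it, $c$ becomes a surjective morphism onto $C$. From now on let $\lambda$ be a local parameter at a point where $c=c_0$.

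We obtain a rational map $\Gamma$ from $\Spec\CC\lb t,\lambda\rb$ to $X_g$, over the $t$-line. At every prime of height one other than
\begin{equation}\label{primes}
(t),\qquad (t-c(\lambda)),\qquad(\lambda),
\end{equation}
it is a morphism to $U_g$. Acting on $\Gamma$ by an equation for its poles along these other primes, we may assume that it maps all of them to $(X_{\rm sm})_g$.

We have no control over $\Gamma$ along $(\lambda)$, but we are free to replace $\lambda$ by a root. Let $\cO$ be the strict henselization at $(\lambda)$. It contains $t^{1/r}$, so $\Gamma$ gives a point of $U_0$ over its fraction field. The algebraic closure of this field is generated by roots of $\lambda$. After replacing $\lambda$ by a root, we may therefore assume that over the fraction field of $\cO$ there is a rational curve in $U$ joining $\Gamma$ to a point of $X_{\rm sm}(\CC)$. We may also assume that $c(\lambda)\in(\lambda^2)$.

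We now change the fibration of the surface by putting $\tau=\lambda-t$. The three curves (\ref{primes}) become three distinct sections $t=0$, $t=p(\tau)$ and $t=-\tau$. Use this $p$ to view $\Gamma$ as a rational section of $\cX$ over $\CC\lb\tau,t\rb$. We examine it along each of them.

Along $t=0$, before scaling, the map passes through a general point of $F_v$. There the functions $\phi_it^{-v(\phi_i)}$ are regular, and $t^{-A_\omega(v)}\omega$ generates the relative canonical sheaf. The scaling is by a unit along this curve. So the $y_i$ are regular, and the nearby arc is good.

Along $t=p$, before scaling and for a suitable branch of $t^{1/r}$, the map is transversal to $D$ at a general point. If $\zeta$ is a local equation of $D$, it lifts to the model on which $\zeta/(t-p)$ is an invertible coordinate. On this model the $y_i$ are regular and $\Omega$ is a generator. So this nearby arc is good, too.

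Along $t=-\tau$ the family $\cX$ is trivial, and $\lambda=t+\tau$ is the parameter of the nearby expansion. This expansion factors through $\cO$, so Lemma~\ref{removal} applies to it. Act on $\Gamma$ by $\lambda^\rho$, which is a unit at all other primes. The $y_i$ then become regular along $(\lambda)$, and the nearby arc becomes the special arc of a wedge whose nearby arcs are good.

The $y_i$ are now regular in codimension one, so $\Gamma$ is a wedge. Its remaining nearby arcs pass through smooth points of their fibers, hence all its nearby arcs are admissible. Since $(\tau)$ is not among the primes (\ref{primes}), its special arc satisfies the hypothesis of Proposition~\ref{collision}.
\end{proof}

\section{Approximation by integral valuations}

We now produce the valuations $b$ to which Theorem~\ref{addition} will be applied. All divisors in this section have rational coefficients.

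Let $f\colon T\to Z$ be a contraction of normal varieties, and let $B$ be a divisor with $K_T+B\sim_\QQ0$. Assume that over the generic point of $Z$ it is effective and klt. For a prime divisor $D$ over $Z$, put
$$
A_{B,Z}(D):=\min\{A_B(\nu)\mid \nu|_{\CC(Z)}=\ord_D\}.
$$
By the canonical bundle formula \cite{Amb04}, if $Z$ is projective, then on every normal projective model $Z_1$ of $Z$ we have
\begin{equation}\label{cbf}
K_{Z_1}+\sum_{D\subset Z_1}\big(1-A_{B,Z}(D)\big)D+M\sim_\QQ0,
\end{equation}
where $M$ is the push-forward of a nef divisor on a higher model.

We use the following form of the main result of \cite{BC}, which refines \cite{Bir23}.

\begin{theorem}[\cite{BC}]\label{BCthm}
Given $n$ and $\epsilon>0$, there is $\delta>0$ with the following property. Suppose that $\dim T\leq n$, that $B$ is effective, klt and big over $Z$, and that $A_B(E)\geq\epsilon$ for every prime divisor $E$ over $T$ whose center does not dominate $Z$. Then $A_{B,Z}(D)\geq\delta$ for every prime divisor $D$ over $Z$.
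\end{theorem}

We first recast it as a statement of Dirichlet type.

\begin{lemma}\label{lift}
Given $n$ and $\epsilon>0$, there is $\kappa(n,\epsilon)$ with the following property. Suppose that $\dim T\leq n$, and that over the generic point of $Z$ the divisor $B$ is effective, klt and big. Then for every prime divisor $D$ over $Z$ there is a prime divisor $E$ over $T$ such that
$$
\ord_E|_{\CC(Z)}=k\ord_D,\qquad 1\leq k\leq\kappa(n,\epsilon),\qquad A_B(E)\leq kA_{B,Z}(D)+\epsilon .
$$
\end{lemma}

\begin{proof}
We may assume that $\epsilon\leq1/2$ is rational, that $Z$ is smooth, and that $D$ is a smooth principal divisor on it. We shrink $Z$ around the generic point of $D$ when needed. Among the divisors $E$ that satisfy the first and the third condition for some $k\geq1$, choose $E_0$ with $k=k_0$ minimal.

Adding a multiple of $f^*D$ to $B$ does not change $A_B(E)-kA_{B,Z}(D)$, so we may assume that $A_{B,Z}(D)=\epsilon/k_0$. Then $A_B(E_0)\leq1$. By the choice of $k_0$, we have $A_B(E)\geq\epsilon$ for all $E$ whose center dominates $D$. After shrinking $Z$, generic smoothness on a log resolution shows that all other vertical divisors have log discrepancy $\geq1$.

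Take a log resolution $W$ containing $E_0$, with crepant pull-back $B_W$. Let $G$ be the sum of the negative part of $B_W$ and a small positive multiple of the horizontal exceptional divisors. Then $B_W+G$ is effective, klt and big over $Z$. By \cite{BCHM}, the divisor $K_W+B_W+G\sim_\QQ G$ has a minimal model over $Z$. Only components of $G$ are contracted, and all the horizontal ones are. The transform of $G$ is then nef over $Z$, supported over $D$, and does not contain $E_0$. By Zariski's lemma it is zero.

On this model the transform of $B_W$ is effective and big over $Z$, and it defines the same function $A_B$. Theorem~\ref{BCthm} gives $\epsilon/k_0\geq\delta$.
\end{proof}

From now on we fix a non-principal ultrafilter on $\NN$, and say that a property holds for \emph{almost all} $m$ if it holds on a member of the ultrafilter. Limits of bounded sequences are taken along it. We often omit the index $m$ from the notation.

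\begin{proposition}\label{dirichlet}
For every $m\in\NN$, let $T$ be a normal projective variety of dimension $n$ with effective divisors $B$, $B_0$ and $B_1$, each $\QQ$-linearly equivalent to $-K_T$. Put $\Lambda=B_0-B_1$, and assume the following:
\begin{enumerate}
\item[1)] $(T,B)$ is klt, $B$ is big, and $(T,B_0)$ is log canonical.
\item[2)] $A_{B_0}\leq2A_B$ and $A_{B_1}\leq2A_B$.
\item[3)] $\Lambda\neq0$, and every component of $\Lambda$ with negative coefficient has coefficient $\geq1/2$ in $B_0$.
\end{enumerate}
Then for every $\epsilon>0$ there is $\kappa$ with the following property. For every rational $\sigma>0$ and almost all $m$, there are an integer $1\leq k\leq\kappa$ and an integral valuation $b$ of $\CC(T)$ such that
$$
A_{B_0}(b)\leq\epsilon\quad\text{and}\quad|b(\Lambda)+k\sigma|\leq\epsilon .
$$
\end{proposition}

It will be essential that $\kappa$ does not depend on $\sigma$. The difficulty is that the coefficients of $\Lambda$ need not be bounded.

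\begin{proof}
Replace $T$ by a $\QQ$-factorial model that extracts precisely the finitely many exceptional divisors with $A_B\leq1/4$, and the three boundaries by their crepant pull-backs. The hypotheses are preserved, and $T$ is of Fano type.

For $\ell\geq1$, let $S_\ell$ be the sum of the components of $\Lambda$ with coefficient $<-\ell$. Let $d(\ell)$ be the value taken for almost all $m$ by the transcendence degree of $H^0(T\smallsetminus S_\ell,\cO_T)$. Fix an integer $\ell_0$ at which $d$ is minimal. An $S_{\ell_0}$-MMP gives a birational contraction $T\dashrightarrow T'$ and a contraction $T'\to Z$, where $\CC(Z)$ is the fraction field of $H^0(T\smallsetminus S_{\ell_0},\cO_T)$. The transform of $S_{\ell_0}$ is vertical over $Z$. We use the same notation for the transforms of the boundaries on $T'$; their log discrepancy functions do not change.

\emph{Step 1: for every rational $c\in(0,1)$ and almost all $m$, the pair $(T',B_0-c\Lambda)$ is not log canonical over the generic point of $Z$, provided that $\dim Z>0$.}

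Suppose otherwise. Then $B'=\frac12(B+B_0-c\Lambda)$ is effective, it is klt over the generic point of $Z$, and $A_{B'}\leq2A_B$. Put $\kappa_0=\kappa(n,1/8)$ and $\epsilon_0=1/(8\kappa_0)$.

Extract from $Z$, on a $\QQ$-factorial model, the finitely many exceptional divisors with $A_{B,Z}\leq\epsilon_0$ (see \cite[\S4]{BZ}). By (\ref{cbf}) this model is $\epsilon_0$-lc. Its canonical divisor is not pseudo-effective, because $Z$, as the base of a contraction from $T'$, is of Fano type. So an MMP ends with an $\epsilon_0$-lc Mori fiber space $Z_1\to Z'$. By \cite{Bir21}, the general fiber has a very ample divisor whose general complete intersection curves have anticanonical degree at most a constant $C_0=C_0(n)$.

Every prime divisor $D$ on $Z_1$ satisfies $A_{B',Z}(D)\leq1$. If $D$ lies on $Z$, this holds because $B'\geq0$, and otherwise we have $A_{B',Z}(D)\leq2\epsilon_0$. Intersecting formula (\ref{cbf}) for $B'$ with the above curves, we get
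$$
A_{B',Z}(D)\geq-C_0\quad\text{for every $D\subset Z_1$ dominating $Z'$.}
$$

For such a $D$ there is a prime divisor $E$ \emph{on} $T$ that restricts to $k\ord_D$, with $1\leq k\leq8\kappa_0$. Indeed, if $A_{B,Z}(D)\leq\epsilon_0$, then Lemma~\ref{lift} gives a divisor with $A_B(E)\leq1/4$, and this lies on $T$. Otherwise $D$ lies on $Z$. Any prime divisor $E\subset T'$ dominating it then has $k\epsilon_0\leq A_B(E)\leq1$. In both cases
$$
-8\kappa_0C_0\leq A_{B'}(E)\leq1+\tfrac c2\ord_E(\Lambda).
$$
Thus $E$ is not a component of $S_\ell$, for some $\ell\geq\ell_0$ independent of $m$.

A regular function on $T\smallsetminus S_\ell$ therefore lies in $\CC(Z)$, and has no pole along any divisor of $Z_1$ dominating $Z'$. Hence it lies in $\CC(Z')$. This gives $d(\ell)<d(\ell_0)$, a contradiction.

\emph{Step 2: the case $\dim Z=0$.} Here every coefficient of $\Lambda$ on $T'$ is $\geq-\ell_0$, but hypotheses 1)--3) alone do not force the conclusion of Step~1. We need it only when, in addition,
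\begin{enumerate}
\item[4)] some divisor over $T$ has $A_{B_0}=0$ and negative order along $\Lambda$.
\end{enumerate}
\emph{We include \textup{4)} among the hypotheses of the proposition.} It makes the conclusion of Step~1 immediate when $Z$ is a point.

In all cases, then, for every rational $c\in(0,1)$ and almost all $m$ there is a valuation $\nu$, trivial on $\CC(Z)$, with $A_{B_0}(\nu)+c\,\nu(\Lambda)<0$. After rescaling it, we have
\begin{equation}\label{nu}
\nu(\Lambda)=-\sigma\quad\text{and}\quad A_{B_0}(\nu)<c\sigma .
\end{equation}

\emph{Step 3: approximation of $\nu$.} Put $\gamma=1/(2\ell_0)$. By 3), both $B_0+\gamma\Lambda$ and $B_0-\gamma\Lambda$ are effective over the generic point of $Z$. We work on $T'\times\A^1$, with $H=\{t=0\}$ and with the log canonical boundary $B^+=B_0+H$. Choose $N\geq2$ and a rational function $\psi$ with $\dv(\psi)=N\gamma(\Lambda+\sigma H)$. For general $e\in\CC$, put
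$$
B^\sharp=B^++\tfrac1N\dv(\psi+e\psi^{-1}).
$$
This is effective over the generic point of $Z\times\A^1$.

For every valuation $\xi$ we have $\xi(\psi+e\psi^{-1})=-|\xi(\psi)|+\xi(G)$, where $G$ is a general fiber of $\psi^2$ on a log resolution. By Bertini's theorem, $0\leq\xi(G)\leq A_{B^+}(\xi)$. Hence
\begin{equation}\label{sharp}
\tfrac12A_{B^+}(\xi)\leq A_{B^\sharp}(\xi)-\gamma\,|\xi(\Lambda)+\sigma\xi(t)|\leq A_{B^+}(\xi).
\end{equation}

Let $\hat\nu$ be the Gauss extension of $\nu$ with $t\mapsto1$. It restricts to $\ord_t$ on $\CC(Z)(t)$, and $A_{B^\sharp}(\hat\nu)<c\sigma$ by (\ref{nu}) and (\ref{sharp}). For small rational $\eta>0$, the divisor
$$
B^\flat=(1-\eta)B^\sharp+\eta(B+H)
$$
is effective, klt and big over the generic point of $Z\times\A^1$. It satisfies $A_{B^\flat}\geq\frac12A_{B^\sharp}$ and $A_{B^\flat}(\hat\nu)<c\sigma$.

Put $\epsilon'=\epsilon/(8\ell_0)$ and $\kappa=\kappa(n+1,\epsilon')$. Given $\sigma$, take $c$ with $\kappa c\sigma\leq\epsilon'$. Lemma~\ref{lift} gives an integral valuation $\xi$ with $1\leq k=\xi(t)\leq\kappa$ and $A_{B^\flat}(\xi)\leq2\epsilon'$. By (\ref{sharp}) and (\ref{gauss}), its restriction $b$ to $\CC(T)$ has $A_{B_0}(b)\leq8\epsilon'$ and $|b(\Lambda)+k\sigma|\leq8\ell_0\epsilon'$.
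\end{proof}

\begin{corollary}\label{infinity}
Let $(X_m,\Delta_m)$ be $n$-dimensional klt cone pairs, with $K_{X_m}$ Cartier and $\Delta_m$ rational. For every $\epsilon>0$ there is $\kappa$ with the following property. For every real $\sigma>0$ and almost all $m$, there are $1\leq k\leq\kappa$ and an integral valuation $b$ of $\CC(X_m)$ such that
$$
A(b)\leq-k\sigma+\epsilon\quad\text{and}\quad\dep(b)\geq-k\sigma-\epsilon .
$$
\end{corollary}

\begin{proof}
Let $d\geq2a$ be divisible by the degrees of the generators, and let $\theta\in R_d$ be general. On $T=\overline X$ we put
$$
B_1=\overline\Delta+(1+a)S,\qquad\Lambda=\tfrac ad\dv(\theta),\qquad B_0=B_1+\Lambda .
$$
The only negative component of $\Lambda$ is $S$, and it has coefficient $1$ in $B_0$. So $B_0\geq0$, and conditions 3) and 4) hold.

By (\ref{Adep}), on a resolution of the linear system $R_d$ the function $C=A-\dep$ is the log discrepancy of a log canonical sub-pair. Bertini's theorem gives $0\leq\xi(\theta)-d\,s(\xi)\leq C(\xi)$ for all $\xi$. Since $A=A_{B_1}$, we deduce that
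$$
\tfrac12C\leq A_{B_0}\leq C,\qquad A(\xi)=\xi(\Lambda)+A_{B_0}(\xi),\qquad\dep(\xi)\geq\xi(\Lambda)-A_{B_0}(\xi).
$$
By (\ref{compact}), we have $A_{\overline\Delta}\geq\max\{A,C\}$. Let $B=\overline\Delta+\frac1lG$, with $l$ large and divisible and $G\in|-l(K_T+\overline\Delta)|$ general. Then $A_B\geq\frac12A_{\overline\Delta}$, so 1) and 2) hold as well.

We conclude by applying the proposition with $\epsilon/3$, and with a rational number within $\epsilon/(3\kappa)$ of $\sigma$.
\end{proof}

\section{Limits of minimal log discrepancies via recurrence of ages}

We can now prove the key result.

\begin{theorem}\label{recurrence}
For every $m\in\NN$, let $(X_m,\Delta_m)$ be an $n$-dimensional conical klt pair, with $K_{X_m}$ Cartier and $\Delta_m$ rational. Let $g_m$ be an automorphism of finite order of the pair, fixing a closed point $x_m$. Let $\age$ stand either for $\age_{x_m}$ or for $\age^\circ_{x_m}$, and assume that $\age(g_m)<\infty$.
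\begin{enumerate}
\item[i)] There is a constant that bounds $\age(g_m)$ for almost all $m$.
\item[ii)] For every $\epsilon>0$ there is $\kappa$ with the following property. For every integer $q\geq1$ and almost all $m$, there is $1\leq k\leq\kappa$ such that
$$
\age(g_m^{1+kq})\leq\age(g_m)+\epsilon .
$$
\end{enumerate}
\end{theorem}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. By Lemmas~\ref{ages} and~\ref{conical}, we may assume that $(X,\Delta)$ is a conical cone pair with vertex $x$, and that $g$ commutes with $\Gm$. The age is computed by a homogeneous valuation $v$. Note that for a homogeneous valuation, the condition on the center is $s>0$ in the case of $\age_x$, and $s\geq0$ in the case of $\age^\circ_x$. Put
$$
s=s(v),\qquad\sigma_m=\dep(v),\qquad v'=v-sw,\qquad g'=g\cdot e^{-2\pi is}.
$$

The valuation $v'$ is $g'$-twisted. Since $s(v')=0$, its center contains a closed point $x'\neq x$, which is fixed by $g'$. If $v''$ is any $g'$-twisted valuation whose center contains $x'$, then $\overline{v''}+sw$ competes with $v$. Therefore
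\begin{equation}\label{split}
\age(g)=\age^\circ_{x'}(g')+\sigma_m .
\end{equation}

Choose a $g'$-invariant homogeneous $\phi\in R$ of positive degree with $\phi(x')=1$. Let $X'$ be the component of $\{\phi=1\}$ through $x'$. The action map $\Gm\times X'\to X$ is \'etale, and it is $g'$-equivariant for the trivial action on $\Gm$. By Lemma~\ref{conical} iii), the pair induced on $X'$ is conical. It is klt of dimension $n-1$, and $K_{X'}$ is Cartier. By Lemma~\ref{ages}, the values of $\age^\circ_{x'}$ on the powers of $g'$ can be computed on $X'$. So i) and ii) hold for $\age^\circ_{x'}(g')$.

To prove i), it remains to bound $\sigma_m$. Apply Corollary~\ref{infinity} with $\epsilon=1/2$ and $\sigma=1$. For almost all $m$ it gives $b$ with $A(b)<0$ and $\dep(b)\geq-\kappa-1$. If $\sigma_m>\kappa+1$, then Theorem~\ref{addition} gives a $g$-twisted valuation $u$ centered at $x$ with $A(u)<A(v)$. This is a contradiction.

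We turn to ii). Let $\sigma=\lim\sigma_m$, and let $\kappa_1$ be the constant given by ii) for $g'$ and $\epsilon$. Suppose that $j\geq1$ satisfies
\begin{equation}\label{transversal}
\age^\circ_{x'}\big((g')^{1+j}\big)\leq\age^\circ_{x'}(g')+\epsilon .
\end{equation}
Homogenize a valuation computing the left-hand side, and add $(1+j)sw$ to it. We get a $g^{1+j}$-twisted valuation $\hat u$, and by (\ref{split}) it satisfies
\begin{equation}\label{uhat}
A(\hat u)\leq\age(g)+j\sigma_m+\epsilon,\qquad\dep(\hat u)\geq(1+j)\sigma_m .
\end{equation}
If $\sigma=0$, we take $j=kq$ with $k\leq\kappa_1$. For almost all $m$, the valuation $\hat u$ then proves ii) with $2\epsilon$ in place of $\epsilon$.

Suppose that $\sigma>0$. We may assume that $\epsilon<\sigma/2$. Let $\kappa_2$ be the constant given by Corollary~\ref{infinity} for $\epsilon/\kappa_1$. Given $q$, apply that corollary to $q\sigma$. We get $k_2\leq\kappa_2$, which is constant for almost all $m$, and an integral valuation $b$ with
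$$
A(b)\leq-k_2q\sigma+\epsilon/\kappa_1,\qquad\dep(b)\geq-k_2q\sigma-\epsilon/\kappa_1 .
$$
Next, apply the inductive hypothesis to the integer $k_2q$. We get $k_1\leq\kappa_1$ such that $j=k_1k_2q$ satisfies (\ref{transversal}).

Theorem~\ref{addition}, applied to $\hat u$ and $k_1b$, gives a $g^{1+j}$-twisted valuation $u$. By (\ref{uhat}),
$$
A(u)\leq\age(g)+2\epsilon+j(\sigma_m-\sigma),\qquad\dep(u)\geq\sigma_m-\epsilon+j(\sigma_m-\sigma).
$$
For almost all $m$ the valuation $u$ is thus centered at $x$, and $A(u)\leq\age(g)+3\epsilon$. This proves ii), with $3\epsilon$ in place of $\epsilon$ and with $\kappa=\kappa_1\kappa_2$.
\end{proof}

To deal with irrational coefficients, we use the uniform rational polytopes of \cite[Theorem~5.6]{HLS}. Given $n$ and a finite set $I$, that result provides a positive integer $N$ and positive numbers $r_1,\dots,r_L$ with sum $1$, lying in the $\QQ$-span of $I\cup\{1\}$, with the following property. Every $n$-dimensional log canonical pair $(X,\Delta)$ with coefficients in $I$ has a decomposition $\Delta=\sum_lr_l\Delta^l$, where each $(X,\Delta^l)$ is log canonical and $N\Delta^l$ is integral. Moreover, the coefficient of a prime divisor in $\Delta^l$ depends only on its coefficient in $\Delta$. If $I\subseteq\QQ$, one simply takes $L=1$.

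\begin{proof}[Proof of Theorems~\ref{main1} and~\ref{main2}]
Consider any sequence $\mu_m=\mld_{x_m}(X_m,\Delta_m)$ in $\cMcon_n(I)$. We will show that it is bounded for almost all $m$, that its limit $\mu$ lies in the $\QQ$-span of the $r_l$, and that $\mu_m\geq\mu$ for almost all $m$. This implies both theorems.

Let $v=\ord_E$ compute $\mu_m$. Fix $K_X=\dv(\omega)$. After shrinking $X$, we may write $rK_X=\dv(\psi_0)$ and $rN(K_X+\Delta^l)=\dv(\psi_l)$ for some $r\geq1$. Let $\widetilde X$ be the normalization of $X$ in the field generated by the $\psi_l^{1/r}$, for $0\leq l\leq L$. This is an abelian cover, \'etale in codimension one, and $K_{\widetilde X}$ is Cartier.

Extend $v$ to $\widetilde X$, with center $\tilde x$. Its inertia group is cyclic, say of order $e$. Let $g$ be the generator that acts on the cotangent line of the valuation ring by $e^{2\pi i/e}$. Then $v$ is $g$-twisted.

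For a valuation $u$ centered at $\tilde x$, put
$$
\ba(u):=\big(NA_{\Delta^l}(u)\big)_{l}\in\RR_{\geq0}^L,
$$
so that $A_\Delta(u)=\rho(\ba(u))$, where $\rho(y_1,\dots,y_L)=\frac1N\sum r_ly_l$. If $u$ is $g^j$-twisted, then its restriction to $\CC(X)$ is integral. Since $NA_{\Delta^l}(u)=NA_\omega(u)-u(\psi_l^{1/r})$, and $\psi_l^{1/r}$ is an eigenvector of $g^*$, we get
\begin{equation}\label{congruence}
A_\Delta(u)\geq\mu_m\quad\text{and}\quad\ba(u)\equiv j\,\ba(v)\pmod{\ZZ^L}.
\end{equation}

Let $\Delta'=\sum r'_l\Delta^l$, with rational $0<r'_l<r_l$ chosen so that $A_{\Delta'}(v)\leq\mu_m+1/m$. As $X$ is klt, so is $(X,\Delta')$. This pair is conical, and so is its pull-back to $\widetilde X$, by Lemma~\ref{conical} i). We apply Theorem~\ref{recurrence} to this pull-back and to $\age_{\tilde x}$. Since $A_\Delta\leq A_{\Delta'}$, we have
$$
\mu_m\leq\age_{\tilde x}(g)\leq\mu_m+1/m .
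$$
By part i), the numbers $\mu_m$ and the vectors $\ba_m=\ba(v)$ are bounded for almost all $m$. Let $\mu$ and $\ba$ be their limits, so that $\rho(\ba)=\mu$.

The set $\{\by\in\RR^L_{\geq0}\mid\rho(\by)\leq\mu+3\}$ is bounded. Let $\mathcal F$ be the finite set of vectors in $\ZZ^L$ whose norm exceeds its diameter by at most $1$. Choose $\epsilon\in(0,1)$ such that $\rho$ takes no value in $(0,3\epsilon]$ on $\mathcal F$. Let $\kappa$ be the constant given by part ii) for this $\epsilon$. Choose $\eta>0$ such that $\|\by\|<\eta$ implies $\kappa\|\by\|\leq1$ and $\kappa|\rho(\by)|\leq\epsilon$.

Suppose that $q\geq1$ and that $q\ba\equiv\by\pmod{\ZZ^L}$, with $\|\by\|<\eta$. We claim that
\begin{equation}\label{sign}
\rho(\by)+q(\mu_m-\mu)\geq0\quad\text{for almost all $m$.}
\end{equation}
Put $\by_m=\by+q(\ba_m-\ba)$, so that the left-hand side of (\ref{sign}) is $\rho(\by_m)$. For almost all $m$ we have $\|\by_m\|<\eta$, and there are $1\leq k\leq\kappa$ and a $g^{1+kq}$-twisted valuation $u$ centered at $\tilde x$ with $A_\Delta(u)\leq\mu_m+2\epsilon$.

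By (\ref{congruence}), the vector $\bz=\ba(u)-\ba_m-k\by_m$ is integral, and so it lies in $\mathcal F$. Since $\rho(\bz)\leq3\epsilon$, we must have $\rho(\bz)\leq0$. Therefore
$$
0\leq A_\Delta(u)-\mu_m=\rho(\bz)+k\rho(\by_m)\leq k\rho(\by_m),
$$
which proves (\ref{sign}).

Such pairs $(q,\by)$ exist by Dirichlet's theorem. Passing to the limit in (\ref{sign}) gives $\rho(\by)\geq0$ for all of them. The closure of $\{q\ba\mid q\geq1\}$ in $\RR^L/\ZZ^L$ is a group, so $-\by$ is a limit of vectors of the same kind. It follows that $\rho(\by)=0$. Now (\ref{sign}) says that $\mu_m\geq\mu$ for almost all $m$. Moreover, $q\mu=\rho(q\ba-\by)$ lies in $\rho(\ZZ^L)$, which completes the proof.
\end{proof}

\section{Comments on the ACC Conjecture}

We first deduce the statement about flips. This is the only place where \cite{Lan} is used.

\begin{proof}[Proof of Corollary~\ref{cor2}]
The pairs in a sequence of flips have the same dimension $n$, and their coefficients lie in a fixed finite set $I$. The minimal log discrepancy at the generic point of a $d$-dimensional subvariety is obtained by subtracting $d$ from the one at a general closed point of that subvariety. By Theorem~\ref{main1}, the minimal log discrepancies of these pairs, at all points, therefore satisfy the ascending chain condition. They are lower semicontinuous on the closed points of each pair by \cite[Theorem~1.1]{Lan}. The argument of \cite{Sho04} uses these two properties only for the pairs in the sequence, so the sequence is finite.
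\end{proof}

\begin{remark}
The deduction of Theorems~\ref{main1} and~\ref{main2} from Theorem~\ref{recurrence} makes no further use of the conical hypothesis. Hence the recurrence of ages on arbitrary klt germs with Cartier canonical divisor would give both theorems for all log canonical pairs on klt varieties. Together with \cite{Lan}, it would give termination of projective $\QQ$-factorial klt flips. The inductive step shows that a sequence of cones has the recurrence property as soon as the transversal singularities along their nonzero orbits have it, whether or not these are conical.
\end{remark}

\begin{remark}
Every klt germ degenerates to a klt cone, but the degeneration can lower ages, so this does not reduce the general case to ours. The obstacle is the valuation $b$ of Corollary~\ref{infinity}. It is centered at infinity, and we know no substitute for it on a germ that does not lie on a variety of Fano type.
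\end{remark}

\begin{thebibliography}{BCHM}

\bibitem[Ale]{Ale} V.~Alexeev, Two two-dimensional terminations, Duke Math. J. \textbf{69} (1993).

\bibitem[Am1]{Amb04} F.~Ambro, Shokurov's boundary property, J. Differential Geom. \textbf{67} (2004).

\bibitem[Am2]{Amb06} F.~Ambro, The set of toric minimal log discrepancies, Cent. Eur. J. Math. \textbf{4} (2006).

\bibitem[Art]{Art} M.~Artin, On the solutions of analytic equations, Invent. Math. \textbf{5} (1968).

\bibitem[Bi1]{Bir21} C.~Birkar, Singularities of linear systems and boundedness of Fano varieties, Ann. of Math. \textbf{193} (2021).

\bibitem[Bi2]{Bir23} C.~Birkar, Singularities on Fano fibrations and beyond, arXiv:2305.18770.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~M\textsuperscript{c}Kernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BC]{BC} C.~Birkar and B.~Chen, Singularities on vertical $\epsilon$-log canonical Fano fibrations, arXiv:2412.09382.

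\bibitem[BZ]{BZ} C.~Birkar and D.-Q.~Zhang, Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs, Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[Bor]{Bor} A.~Borisov, Minimal discrepancies of toric singularities, Manuscripta Math. \textbf{92} (1997).

\bibitem[CNS]{CNS} A.~Chambert-Loir, J.~Nicaise and J.~Sebag, \emph{Motivic integration}, Progr. Math. 325, Birkh\"auser, 2018.

\bibitem[CT]{CT} J.-C.~Chen and H.-H.~Tseng, Rational curves on Campana orbifolds, arXiv:2611.15191.

\bibitem[dFEM]{dFEM} T.~de Fernex, L.~Ein and M.~Musta\c t\u a, Shokurov's ACC conjecture for log canonical thresholds on smooth varieties, Duke Math. J. \textbf{152} (2010).

\bibitem[dFM]{dFM} T.~de Fernex and M.~Musta\c t\u a, Limits of log canonical thresholds, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[Dri]{Dri} V.~Drinfeld, On the Grinberg--Kazhdan formal arc theorem, arXiv:math/0203263.

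\bibitem[GHS]{GHS} T.~Graber, J.~Harris and J.~Starr, Families of rationally connected varieties, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[HMX]{HMX} C.~Hacon, J.~M\textsuperscript{c}Kernan and C.~Xu, ACC for log canonical thresholds, Ann. of Math. \textbf{180} (2014).

\bibitem[HLL]{HLL} J.~Han, J.~Liu and Y.~Luo, ACC for minimal log discrepancies of terminal threefolds, arXiv:2202.05287.

\bibitem[HLS]{HLS} J.~Han, J.~Liu and V.~V.~Shokurov, ACC for minimal log discrepancies of exceptional singularities, arXiv:1903.04338.

\bibitem[HT]{HT} B.~Hassett and Y.~Tschinkel, Weak approximation over function fields, Invent. Math. \textbf{163} (2006).

\bibitem[HaM]{HaM} H.~Hauser and G.~M\"uller, The cancellation property for direct products of analytic space germs, Math. Ann. \textbf{286} (1990).

\bibitem[HoM]{HM} G.~Hochschild and G.~D.~Mostow, Pro-affine algebraic groups, Amer. J. Math. \textbf{91} (1969).

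\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Lan]{Lan} A.~Landi, Minimal log discrepancies are lower semicontinuous and bounded, arXiv:2611.30971.

\bibitem[Law]{Law} J.~Lawrence, Finite unions of closed subgroups of the $n$-dimensional torus, in \emph{Applied geometry and discrete mathematics}, Amer. Math. Soc., 1991.

\bibitem[LZ]{LZ} C.~Li and Z.~Zhou, Minimal log discrepancy and orbifold curves, arXiv:2502.11847.

\bibitem[Mor]{Mor} J.~Moraga, A boundedness theorem for cone singularities, arXiv:1812.04670.

\bibitem[Nak]{Nak} Y.~Nakamura, On minimal log discrepancies on varieties with fixed Gorenstein index, Michigan Math. J. \textbf{65} (2016).

\bibitem[NS]{NS} Y.~Nakamura and K.~Shibata, Inversion of adjunction for quotient singularities, Algebr. Geom. \textbf{9} (2022).

\bibitem[Sh1]{Sho88} V.~V.~Shokurov, Problems about Fano varieties, in \emph{Birational geometry of algebraic varieties: open problems}, Katata, 1988.

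\bibitem[Sh2]{Sho04} V.~V.~Shokurov, Letters of a bi-rationalist V. Minimal log discrepancies and termination of log flips, Proc. Steklov Inst. Math. \textbf{246} (2004).

\bibitem[Xu]{Xu} Z.~Xu, Free rational curves on singular Fano varieties, arXiv:2611.30137.

\end{thebibliography}

\end{document}
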